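\documentclass[a4paper,11pt]{article}
\title{\bf Euler characteristics of stable pair moduli spaces via monodromy of vanishing cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{problem}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\gG}{\mathcal{G}}
\newcommand{\iI}{\mathcal{I}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\lL}{\mathcal{L}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\pP}{\mathcal{P}}
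\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\dR}{\mathbf{R}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\End}{\mathcal{E}nd}
\newcommand{\ol}{\overline}
\DeclareMathOperator{\Crit}{Crit}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ree}{Re}

\begin{document}
\maketitle

\begin{abstract}
Toda proved that the generating function of the topological Euler characteristics of stable pair moduli spaces on a Calabi-Yau 3-fold is a product of two factors, and deduced its rationality. We compute both factors, for every Calabi-Yau 3-fold and every curve class, from stable sheaves of holomorphic Euler characteristic one. The answer is a Gopakumar-Vafa product twisted by roots of unity, which are eigenvalues of monodromy. It gives a multiple cover formula for Joyce's unweighted invariants. It also shows that the genus zero Gromov-Witten invariants are determined by the topological Euler characteristics of the Hilbert schemes of curves.
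\end{abstract}

\section{Introduction}
Stable pairs on a Calabi-Yau 3-fold can be counted by a virtual class, or by the topological Euler characteristic of their moduli space. The first count is deformation invariant, and its generating function has the form predicted by Gopakumar and Vafa. The second count jumps under deformations and ignores the scheme structure. In this article we find the Gopakumar-Vafa form of the second count, and show that it nevertheless determines the genus zero part of the first.

\subsection{Rationality and strong rationality}
Let $X$ be a smooth projective complex 3-fold with $K_X\cong\oO_X$. A \textit{stable pair}~\cite{PT} is a section $\oO_X\to F$ of a pure one dimensional sheaf which generates $F$ outside a finite set. Let $P_n(X,\beta)$ be the moduli space of stable pairs with $[F]=\beta$ and $\chi(F)=n$, and put
$$Z_{\rm PT}(q,v)=\sum_{n,\beta}\deg[P_n(X,\beta)]^{\rm vir}q^nv^\beta,\qquad
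Z^{eu}(q,v)=\sum_{n,\beta}e(P_n(X,\beta))q^nv^\beta.$$
Our starting point is the following theorem. The numbers $N^{eu}_{n,\beta}\in\QQ$ in it are Joyce's Euler characteristic invariants of one dimensional semistable sheaves, and $L^{eu}_\beta(q)$ counts $\mu$-limit semistable objects.

\begin{thm}\label{toda}{\bf\cite[Theorem~4.7, Lemmas~4.3, 4.5]{T1}}
We have
\begin{align}\label{eq:toda}
Z^{eu}=\Bigl(\sum_{\beta\ge0}L^{eu}_\beta(q)v^\beta\Bigr)\cdot
\exp\Bigl(\sum_{\beta>0,\,n>0}nN^{eu}_{n,\beta}q^nv^\beta\Bigr).
\end{align}
Each $L^{eu}_\beta(q)$ is a Laurent polynomial symmetric in $q\leftrightarrow1/q$, with $L^{eu}_0=1$, and $N^{eu}_{n,\beta}$ is an even periodic function of $n$.
\end{thm}

So the coefficients of $Z^{eu}$ are rational functions of $q$. Bridgeland~\cite{Bri} proved rationality for $Z_{\rm PT}$ when $H^1(\oO_X)=0$. Much more is now known about $Z_{\rm PT}$. Pardon's proof of the GW/PT correspondence~\cite{Par}, together with~\cite{IP,DIW}, shows that it is a Gopakumar-Vafa product. This property is called \textit{strong rationality}. By~\cite[Theorem~6.4]{T2}, it amounts to the multiple cover formula
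\begin{align}\label{eq:mcf}
N_{n,\beta}=\sum_{k|(n,\beta)}\frac1{k^2}N_{1,\beta/k}
\end{align}
for the virtual analogues of $N^{eu}_{n,\beta}$.

These arguments deform the complex or almost complex structure, so they do not apply to $Z^{eu}$. Maulik and Thomas~\cite{MTh} proved (\ref{eq:mcf}) for $N^{eu}_{n,\beta}$ on ${\rm K3}\times\CC$. In general it fails, whatever signs are inserted: see Example~\ref{ex:width}.

\subsection{Monodromy weights}
Suppose that a scheme $M$ is, analytically near a point $x$, the critical locus of a holomorphic function $f$ on a manifold $U$. Let $T$ be the monodromy on the cohomology of the Milnor fiber $MF_x$. For $k\ge0$ we set
\begin{align}\label{eq:nuk}
\nu_k(x)=(-1)^{(k-1)\dim U}\Bigl(1-\sum_i(-1)^i\tr(T^k|H^i(MF_x,\QQ))\Bigr)\in\ZZ.
\end{align}
This depends only on $(M,x)$, by Lemma~\ref{lem:intrinsic}, and it is periodic in $k$. The function $\nu_0$ is Behrend's function~\cite{Beh}, whose integral is the virtual count. By A'Campo's theorem~\cite{AC}, the function $\nu_1$ is identically one. Thus the two ways of counting are the first two terms of a periodic sequence. We shall see that the other terms appear in $Z^{eu}$ through multiple covers.

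\subsection{Main result}
Let $M_\beta$ be the moduli space of stable sheaves $F$ on $X$ with $[F]=\beta$ and $\chi(F)=1$. In subsection~\ref{sub:inv} we attach to it integers $n_{g,\beta,\zeta}$, indexed by a genus $g\ge0$ and a root of unity $\zeta$. They are obtained by applying the recipe of Maulik and Toda~\cite{MT} to each generalized eigensheaf of the monodromy on vanishing cycles. Only finitely many are non-zero for a given $\beta$. In genus zero they are characterized by
\begin{align}\label{eq:genus0}
\sum_\zeta n_{0,\beta,\zeta}\,\zeta^k=(-1)^k\int_{M_\beta}\nu_k\,de,\qquad k\ge0.
\end{align}

\begin{thm}{\bf[Theorem~\ref{thm:main}]}
The two factors of (\ref{eq:toda}) are
\begin{align}
\label{eq:N}
\exp\Bigl(\sum_{\beta>0,\,n>0}nN^{eu}_{n,\beta}q^nv^\beta\Bigr)
&=\prod_{\beta>0,\,\zeta}\ \prod_{j\ge1}(1-\zeta q^jv^\beta)^{jn_{0,\beta,\zeta}},\\
\label{eq:L}
\sum_{\beta\ge0}L^{eu}_\beta(q)v^\beta
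&=\prod_{\beta>0,\,\zeta}\ \prod_{g\ge1}\ \prod_{|j|<g}
(1-\zeta q^jv^\beta)^{(-1)^{j-1}\binom{2g-2}{g-1+j}n_{g,\beta,\zeta}}.
\end{align}
\end{thm}

If each $1-\zeta q^jv^\beta$ is replaced by $1-q^jv^\beta$ and the exponents are kept, the product of (\ref{eq:N}) and (\ref{eq:L}) becomes $Z_{\rm PT}(-q,v)$. The formula also holds over each point of the Chow variety, and there $X$ need not be compact (Theorem~\ref{thm:local}). The first consequence is the correct form of (\ref{eq:mcf}).

\begin{cor}{\bf[Corollary~\ref{cor:mcf}]}
For all $n\in\ZZ$ and $\beta>0$, we have
\begin{align}\label{eq:mcfeu}
N^{eu}_{n,\beta}=\sum_{k|(n,\beta)}\frac{(-1)^{k-1}}{k^2}\int_{M_{\beta/k}}\nu_k\,de.
\end{align}
\end{cor}

This formula can be inverted. Since $\nu_k=\nu_0$ for sufficiently divisible $k$, it expresses virtual invariants through Euler characteristics.

\begin{cor}{\bf[Corollary~\ref{cor:gw}]}
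For $\beta>0$ and all sufficiently divisible $k$, we have
\begin{align}\label{eq:recover}
\deg[M_\beta]^{\rm vir}=-k^2\sum_{l|k}\mu(k/l)\,N^{eu}_{l,k\beta},
\end{align}
where $\mu$ is the M\"obius function. The topological Euler characteristics of the Hilbert schemes of subschemes of dimension at most one determine all the genus zero Gromov-Witten invariants of $X$ in non-zero classes.
\end{cor}

For the local invariants, the restriction to genus zero is necessary (Example~\ref{ex:elliptic}).

\subsection{The proof and earlier work}
We embed a neighborhood of an arbitrary curve in $X$ into a torsor under the canonical bundle of an open subset of $\PP^2$. The moduli spaces on $X$ then differ from those on $\Tot(K_{\PP^2})$ by a potential $f$ on the space of plane curves. We show that their monodromy weights are computed by the vanishing cycles of $f$. Finally we use two theorems on $\PP^2$, due to Maulik and Shen~\cite{MS} and to Zhao~\cite{Zh}. They are stated in Theorems~\ref{thm:MS} and~\ref{thm:zhao}. The second is from a recent preprint, and our results depend on it.

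The idea of transporting a Macdonald type formula by vanishing cycles on the base is due to Maulik and Toda~\cite{MT}, who treated irreducible cycles on local surfaces. For local curves, potentials on a Hitchin base were constructed by Kinjo and Masuda~\cite{KM} and applied by Kinjo and Koseki~\cite{KK}. Our charts combine Diaconescu's ADHM sheaves~\cite{Dia} with contour integral potentials like those of Ferrari~\cite{Fer}. Proposition~\ref{prop:compare} is an analogue, on an open part of the critical locus, of the deformed dimensional reduction of Davison and P\u{a}durariu~\cite{DP}.

\subsection{Convention}
Curve classes lie in $H_2(X,\ZZ)$ modulo torsion, and $\beta>0$ means that $\beta$ is effective and non-zero. We use the analytic topology, and complex spaces are Hausdorff. One dimensional sheaves have compact support. A holomorphic section over a compact set means a section over a neighborhood of it. The symbol $\int\cdot\,de$ denotes integration with respect to the Euler characteristic.

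\section{Monodromy of vanishing cycles}
This section contains the topological part of the argument. For the basic properties of vanishing cycles, see~\cite{Dim}.

\subsection{Setting}
Let $\Lambda=\ZZ[\CC^\ast]$ be the Grothendieck ring of finite dimensional complex vector spaces with an automorphism. It has a basis $[\zeta]$ indexed by eigenvalues. We set
$$\varepsilon=-[-1],\qquad \tr_k[\zeta]=\zeta^k.$$
Then $\varepsilon^2=1$ and $\tr_k\varepsilon=(-1)^{k-1}$. Let $a$ be a series in $v$ without constant term, with coefficients in $\Lambda((q))$. We put
$$\Exp(a)=\exp\Bigl(\sum_{k\ge1}\frac{\Psi_k(a)}k\Bigr),\qquad
\Psi_k([\zeta]q^nv^\gamma)=[\zeta^k]q^{kn}v^{k\gamma}.$$
If $a$ is the class of a graded complex, then $\Exp(a)$ is the class of its symmetric algebra, formed with Koszul signs.

For a holomorphic function $f$ and a complex of sheaves $K$, we have the triangle $\phi_fK\to K|_{f^{-1}(0)}\to\psi_fK$ of vanishing and nearby cycles. Recall that
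\begin{align}\label{eq:psi}
H^i(\psi_fK)_x=\varinjlim_{O\ni x}H^i(\widetilde O,K),
\end{align}
where $\widetilde O$ is the covering of $O\setminus f^{-1}(0)$ defined by $\log f$. For constructible $K$, let $\Phi_f(K,x)\in\Lambda$ be the class of $(\phi_fK)_x$ with its monodromy. It is additive in $K$. We write $\Phi_f(x)$ when $K=\QQ$. The following facts will be used.
\begin{itemize}
\item[(V1)] The functor $\phi_f$ is perverse t-exact and commutes with proper direct images. For a compact analytic subset $A\subset f^{-1}(0)$, the class of $\dR\Gamma(A,\phi_fK)$ is $\int_A\Phi_f(K,x)\,de$. The last statement follows by splitting $\phi_fK$ into generalized eigensheaves.
\item[(V2)] (Thom-Sebastiani~\cite{Mas}.) There is a natural isomorphism, compatible with monodromy,
$$(\phi_fK)_x\otimes(\phi_{f'}K')_{x'}\cong\phi_{f\boxplus f'}(K\boxtimes K')_{(x,x')}.$$
It is induced by the K\"unneth map on local cohomology and the inclusion of $\{\Ree f\le0\}\times\{\Ree f'\le0\}$ in $\{\Ree(f\boxplus f')\le0\}$. Hence its iterates commute with permutations of the factors.
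\item[(V3)] Let $x$ be a critical point of a function $f$ on a manifold, with $f(x)=0$. The eigenvalues of the monodromy are roots of unity, and $\tr_1\Phi_f(x)=1$ by~\cite{AC}.
\end{itemize}
Note that $\Phi_{z^2}(0)=\varepsilon$.

\subsection{The function $\nu$}
\begin{defi}
Let $M$ be a complex space which is isomorphic near $x$ to $\Crit(f)\subset U$, where $U$ is a manifold and $f(x)=0$. We define
$$\nu(x)=\varepsilon^{\dim U}\Phi_f(x)\in\Lambda.$$
\end{defi}
The function (\ref{eq:nuk}) is $\nu_k=\tr_k\nu$. The next lemma is proved with a Kuo type vector field. For families with constant Jacobian ideal, compare~\cite{JST}.

\begin{lem}\label{lem:intrinsic}
The class $\nu(x)$ depends only on the germ $(M,x)$.
\end{lem}
\begin{proof}
By (V2), adding a square in a new variable does not change $\nu$. By the splitting lemma, it is enough to compare $f_0,f_1\in\fm^3\subset\CC\{z_1,\ldots,z_r\}$, where $r=\dim T_xM$. An isomorphism of their critical loci lifts to a change of coordinates. So we may assume that they have the same Jacobian ideal $J$.

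Put $f_t=f_0+t(f_1-f_0)$. The partial derivatives of $f_t$ lie in $J$. They span $J/\fm J$ for $t$ in a Zariski open subset of $\CC$, which is connected and contains $0$ and $1$. Let $t_0$ be in this subset. By Nakayama's lemma the derivatives generate $J$ near $(z,t)=(0,t_0)$. Every germ $f\in\fm$ satisfies $|f|\le c|z||\nabla f|$ for some $c$, as one checks along arcs. Therefore
$$|f_0|+|f_1|\le c'|z||\nabla_zf_t|$$
near $(0,t_0)$. Move $t$ along a short segment from $t_0$, and let $z$ follow the equation
$$\dot z=-\dot t\,(f_1-f_0)\ol{\nabla_zf_t}/|\nabla_zf_t|^2.$$
It is defined where $f_t\ne0$, it preserves the value of $f_t$, and $|\dot z|\le c'|\dot t||z|$. So its flow identifies the germs at $0$ of $\{f_{t_0}\ne0\}$ and $\{f_t\ne0\}$, compatibly with the functions. By (\ref{eq:psi}), the class $\Phi_{f_t}(0)$ is locally constant in $t$.
\end{proof}

If a projective scheme is locally a critical locus, then $\nu$ is analytically constructible on it, and so algebraically constructible by Chow's theorem.

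\subsection{Deformation of a homogeneous potential}
In this subsection we consider the following data.
\begin{itemize}
\item A stack $\fA=[A/G]$, where $A$ is a smooth variety and $G$ is a product of general linear groups, and an action of $\CC^\ast$ on $A$ commuting with $G$.
\item An algebraic function $W$ on $\fA$ of weight one, and a $\CC^\ast$-invariant algebraic map $\pi\colon\fA\to E$ to a vector space.
\item A holomorphic function $f$ on a ball $0\in B\subset E$, with $f(0)=0$. We put $W_t=W+tf\circ\pi$.
\item An open substack
$$Z\subset\{(a,t)\in\pi^{-1}(B)\times\CC : dW_t(a)=0\},$$
invariant under $(a,t)\mapsto(\lambda a,\lambda t)$. We assume that $Z$ is a complex space, proper over $B\times\CC$.
\end{itemize}
Let $Z_t$ be the fiber over $t$, and set $\kK_t=\dR\pi_\ast(\phi_{W_t}\QQ|_{Z_t})$. Since $W_t(ta)=tW_1(a)$, we have $\kK_t\cong\kK_1$ for real $t>0$, compatibly with monodromy.

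\begin{prop}\label{prop:compare}
The following holds in $\Lambda$:
\begin{align}\label{eq:compare}
\int_{Z_1\cap\pi^{-1}(0)}\Phi_{W_1}\,de=\Phi_f(\kK_0,0).
\end{align}
\end{prop}

The map $\pi$ is not proper, so we shall work on a compact region. For this we need a standard lemma.

\begin{lem}\label{lem:cut}
Let $H$ be an analytic subset of a manifold, and $u$ a holomorphic function on $H$. Fix a Whitney stratification of $(H,u^{-1}(0))$. Let $Q\subset H$ be defined by finitely many smooth inequalities, with all faces transverse to the strata. Then $\phi_u(\QQ_Q)\cong(\phi_u\QQ_H)|_Q$.
\end{lem}
\begin{proof}
Take a point on a face of codimension $k$. By Thom's isotopy lemma, the pair $(H,u^{-1}(0))$ is locally a product with $\mathbb{R}^k$, and $Q$ corresponds to an orthant. So $Q\setminus u^{-1}(0)\subset H\setminus u^{-1}(0)$ is a homotopy equivalence on a basis of neighborhoods. Now use (\ref{eq:psi}).
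\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:compare}]
\textit{Step 1. It is enough to prove (\ref{eq:compare}) modulo $\ZZ\cdot[1]$.}
Replace $(\fA,E,f)$ by $(\fA\times\CC,E\times\CC,f+z^2)$, and $Z$ by the subspace $\{tz=0\}$ of $Z\times\CC$. The assumptions still hold. By (V2) both sides of (\ref{eq:compare}) are multiplied by $\varepsilon$. If their difference $\Delta$ and $\varepsilon\Delta$ both lie in $\ZZ\cdot[1]$, then $\Delta=0$.

\smallskip
\textit{Step 2. We replace $\fA$ by a manifold.}
The set $Z_\ast=Z_0\cap\pi^{-1}(0)$ is compact, and its preimage in $A$ is a principal $G$-bundle. Let $G_c\subset G$ be a maximal compact subgroup. A choice of Hermitian metrics gives a smooth equivariant map $m$ from this bundle to $G/G_c\cong\sqrt{-1}\,{\rm Lie}(G_c)$, with compact zero set. Extend $m$ to a neighborhood of the zero set in $A$, and average over $G_c$. If the neighborhood is small, then $m$ is submersive along the $G$-orbits and $G_c$ acts freely. So $U=m^{-1}(0)/G_c$ is a Hausdorff manifold containing $Z_\ast$. It is \'etale over $\fA$, and inherits a complex structure.

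A local isomorphism of complex spaces which is injective on a compact set is injective near that set. Since $Z$ is open in the critical family and proper, we may shrink $U$ so that the following holds. For small $|t|$, and over a small ball around $0\in E$, the critical locus of $W_t$ on $U$ is $Z_t$. Choose a proper smooth function $\rho\colon U\to[0,\infty)$ vanishing near $Z_\ast$. Making $|t|$ and the ball smaller, we have $\rho=0$ on these critical loci.

\smallskip
\textit{Step 3. We choose a compact region.}
Let $\lL\subset T^\ast E$ be the set of $(\pi(a),\xi)$ such that
\begin{align}\label{eq:lag}
dW+\pi^\ast\xi=0\quad\text{at }a\in\fA.
\end{align}
Contracting (\ref{eq:lag}) with the vector field of the $\CC^\ast$-action gives $W(a)=0$. Hence the form $\langle\xi,d\pi\rangle=-dW$ vanishes on the variety of such $(a,\xi)$. So $\lL$ is a conic isotropic constructible set. Fix a Whitney stratification of $B$, adapted to $f^{-1}(0)$, $\kK_0$ and $\kK_1$, whose conormal bundles cover $\lL|_B$. We set
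$$r=|\pi|^2,\qquad Q=\{\rho\le c,\ r\le\delta^2\}\subset U,\qquad
H=\{(a,t,w)\in U\times\CC^2 : W_t(a)=tw\}.$$
Fix Whitney stratifications of $(U,W_t^{-1}(0))$ for all $t\in\QQ$, and of $(H,\{t=0\})$. By Sard's theorem we can choose $c>0$, and then an arbitrarily small $\delta>0$, such that the faces of $Q$ are transverse to all of their strata. We take $\delta$ so small that the closed ball $\ol B_\delta$ is a Milnor ball for the stratification of $B$. By L\^e's fibration theorem~\cite{Le}, there is $w_0>0$ with the following property.
\begin{itemize}
\item[$(\star)$] At points of $\ol B_\delta$ with $0<|f|<w_0$, the function $f$ is submersive on each stratum, and on the intersection of each stratum with $\partial\ol B_\delta$.
\end{itemize}

Let $H_{t,w}\subset U$ be the fiber of $H$. We claim that, for small $t_0$, it is smooth along $Q$ and transverse to the faces of $Q$ whenever
\begin{align}\label{eq:range}
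0<|t|<t_0,\qquad 0<|w|<w_0.
\end{align}
Along $Q\cap\{\rho=c\}$ this holds for $H_{0,w}=W^{-1}(0)$, and so for small $t$ by compactness. Suppose that it fails at a point $a$ with $\rho(a)<c$. Then $dW_t=\kappa\,\partial r$ at $a$ for some $\kappa\in\CC$, with $\kappa=0$ unless $r(a)=\delta^2$. This equation has the form (\ref{eq:lag}). Therefore $W(a)=0$ and $f(\pi(a))=w$. Moreover $t\,df-\kappa\,\partial|b|^2$ is conormal to the stratum through $b=\pi(a)$. This contradicts $(\star)$, and the claim follows.

Thus the spaces $H_{t,w}\cap Q$ form a fiber bundle over (\ref{eq:range}). Let $\Theta\in\Lambda$ be the class of the cohomology of a fiber, with its monodromy around $w=0$. Let $\gG$ be the direct image of the constant sheaf under the proper map $(t,w)\colon H\cap(Q\times\CC^2)\to\CC^2$. We show that each side of (\ref{eq:compare}) is $-\Theta$ modulo $\ZZ\cdot[1]$.

\smallskip
\textit{Step 4. The left hand side.}
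Fix a rational number $0<t<t_0$. The restriction of $\gG$ to $\{t\}\times\CC$ is $\dR(W_t/t)_\ast\QQ_Q$. Its vanishing cycles at $w=0$ have class $-\Theta$ modulo $\ZZ\cdot[1]$. By properness and Lemma~\ref{lem:cut}, they are
$$\dR\Gamma(Q,\phi_{W_t}\QQ)=\dR\Gamma(\ol B_\delta,\kK_t)\cong(\kK_1)_0.$$
By (V1), the class of $(\kK_1)_0$ is the left hand side of (\ref{eq:compare}).

\smallskip
\textit{Step 5. The right hand side.}
The restriction of $\gG$ to $t=0$ is constant. So on $0<|w|<w_0$ the complex $\phi_t\gG$ has locally constant cohomology, whose monodromy in $w$ has class $-\Theta$ modulo $\ZZ\cdot[1]$.

Put $w'=w-f\circ\pi$, so that $H=\{W=tw'\}$. At a point with $t=w'=0$, a Milnor fiber of $t$ is $\{a\in O:|W(a)|<|t|\eta\}$, where $O\subset U$ is a small ball and $\eta$ bounds $|w'|$. This is a Milnor tube, which is contractible. Hence $\phi_t\QQ_H$ vanishes along $w'=0$. Where $w'\neq0$, we have $H=U\times\CC^\ast$ and $t=W/w'$. The automorphism $(a,w')\mapsto(w'a,w')$ of $\fA\times\CC^\ast$ pulls $W/w'$ back to $W$, and preserves $Z_0\times\CC^\ast$ and $\pi$. So over $\ol B_\delta$ we have
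$$\dR(\pi,w')_\ast\phi_t\QQ_H\cong\kK_0\boxtimes j_!\QQ,\qquad j\colon\CC^\ast\hookrightarrow\CC.$$
By properness and Lemma~\ref{lem:cut}, the complex $\phi_t\gG$ is the direct image of this under $w=w'+f$. Its stalk at $w$ is the relative cohomology
$$\dR\Gamma(\ol B_\delta,\ol B_\delta\cap f^{-1}(w);\kK_0).$$
With its monodromy in $w$, this has class $\Phi_f(\kK_0,0)$.
\end{proof}

\section{Planar models and critical charts}\label{sec:planar}
In this section, $X$ is a smooth quasi-projective 3-fold and $C\subset X$ is a reduced projective curve, with arbitrary singularities. We assume that there is a nowhere vanishing holomorphic 3-form $\Omega$ near $C$.

\subsection{Construction of planar models}
Let $S=\PP^2\setminus\{o\}=\Tot(\oO_{\PP^1}(1))$ for a point $o$. Take an affine coordinate $x$ on $\PP^1$ and a fiber coordinate $y$. We write
$$\Delta_0=\{|x|\le1\},\qquad\Delta_\infty=\{|x|\ge1\}\subset\PP^1,\qquad
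\oint=\frac1{2\pi\sqrt{-1}}\int_{|x|=1}.$$
Let $\ol C\subset S$ be a reduced compact curve which is \'etale over the circle $|x|=1$. Let $h(x,y)$ be holomorphic near $\ol C\cap\{|x|=1\}$ and zero on $\ol C$. For a small neighborhood $S'$ of $\ol C$ and $t\in\CC$, let
$$Y_t\longrightarrow S'$$
be the $K_S$-torsor which is trivial over $\Delta_0$ and over $\Delta_\infty$, with transition function the translation by $t\,h_y\,dx\wedge dy$. Here $h_y=\partial h/\partial y$. In particular $Y_0$ is open in $\Tot(K_{\PP^2})$.

\begin{defi}
A \textit{planar model} of $(X,C)$ consists of such $\ol C$ and $h$, and an open embedding of a neighborhood of $C\subset X$ into $Y_1$ which maps $C$ birationally onto $\ol C$.
\end{defi}

\begin{prop}\label{prop:model}
A planar model exists. In any planar model, every compact reduced curve in $Y_1$ lying over $\ol C$ is contained in $C$.
\end{prop}
\begin{proof}
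Let $p\colon X\dashrightarrow\PP^2$ be a general linear projection. Failure to be a submersion at a given point has codimension two among projections. So $p$ is a submersion near $C$. It maps $C$ birationally onto a curve $\ol C$. Choose $o\notin\ol C$, and choose $x$ so that $\ol C$ is \'etale over the unit circle.

By a \textit{primitive} we mean a local section $\lambda$ of $p^\ast K_S\subset\Omega^2_X$ with $d\lambda=\Omega$. Primitives exist locally, by integration along the fibers of $p$. Two of them differ locally by the pull-back of a 2-form on $S$. A primitive is a map to $\Tot(K_S)$ over $S$, and this map is a local isomorphism because $\Omega$ does not vanish.

Finitely many points $s\in\ol C$ have more than one preimage in $C$. For each of them, fix germs of primitives at the preimages, with pairwise distinct values in the fiber of $K_S$ at $s$. Consider the germs of primitives along $C$ which, at all the preimages of such an $s$, differ from the fixed germs by one and the same 2-form. They form a torsor on $\ol C$ under the sheaf of germs of sections of $K_S$ along $\ol C$.

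The part of $\ol C$ over $\Delta_0$ has a basis of Stein neighborhoods in $S$, and so does the part over $\Delta_\infty$. Hence the torsor has sections $\lambda_0$ and $\lambda_\infty$ over these parts. Over the circle we have $\lambda_\infty-\lambda_0=a(x,y)\,dx\wedge dy$. Define $h$ by integrating $a$ with respect to $y$, starting from each sheet of $\ol C$. Then $\lambda_0$ and $\lambda_\infty$ glue to a local isomorphism from a neighborhood of $C$ to $Y_1$. It is injective on $C$, so it is an open embedding near $C$.

For the second statement, pull $Y_1$ back to the normalization of a component of $\ol C$. There $C$ gives a section, which identifies the torsor with a line bundle of negative degree. The only compact irreducible curve in such a line bundle is the zero section.
\end{proof}

We fix a planar model. Let $B_d=\bigoplus_{k=1}^dH^0(\oO_{\PP^1}(k))\subset|\oO_{\PP^2}(d)|$ be the space of curves of degree $d$ in $S$. For an effective cycle $\gamma$ on $C$, we denote its push-forward by $\ol\gamma\in B_d$, where $d=d(\gamma)$. For a monic polynomial $b(x,y)$ in $y$ close to the equation of $\ol\gamma$, set
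\begin{align}\label{eq:f}
f(b)=\oint\Bigl(\sum_{b(x,y)=0}h(x,y)\Bigr)dx,
\end{align}
counting the roots $y$ with multiplicity. The function $f$ is holomorphic, vanishes at each $\ol\gamma$, and is additive under sums of curves.

Let $\omega=\Omega^1_{\PP^1}$, so that $K_S$ is the pull-back of $\omega(-1)$. Compact curves in $Y_t$ are finite over $\PP^1$. Push-forward therefore identifies pure one dimensional sheaves on $Y_t$, also in flat families, with the following data. The first is a vector bundle $V$ on $\PP^1$ with a map $\theta\colon V\to V(1)$, whose spectral curve $b=\det(y-\theta)$ lies in $S'$. The second is a pair of sections $\eta_i$ of $\End(V)\otimes\omega(-1)$ over $\Delta_i$, for $i=0,\infty$, which commute with $\theta$ and satisfy
\begin{align}\label{eq:glue}
\eta_\infty-\eta_0=t\,h_y(x,\theta)\,dx.
\end{align}
In these terms $f=\oint\tr h(x,\theta)\,dx$, and
\begin{align}\label{eq:df}
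df(\dot\theta)=\oint\tr\bigl(h_y(x,\theta)\dot\theta\bigr)\,dx.
\end{align}

\subsection{Stable sheaves as a critical locus}
A one dimensional sheaf with $\chi=1$ is stable if and only if all its proper subsheaves have $\chi\le0$. Let $M_\gamma\subset M_\beta$ be the locus of sheaves with fundamental cycle $\gamma$. Let $\pi\colon M^{\rm pl}_d\to|\oO_{\PP^2}(d)|$ be the moduli space of stable sheaves on $\PP^2$ of degree $d$ with $\chi=1$. It is smooth and projective, of dimension $d^2+1$.

\begin{prop}\label{prop:sheaf}
The germ of $M_\beta$ along $M_\gamma$ is isomorphic to the germ of $\Crit(f\circ\pi)\subset M^{\rm pl}_d$ along its fiber over $\ol\gamma$.
\end{prop}
\begin{proof}
The cotangent space of $M_d^{\rm pl}$ at $\ol F=(V,\theta)$ is the first hypercohomology of
$$[\theta,\cdot]\colon\End(V)\otimes\omega(-1)\longrightarrow\End(V)\otimes\omega.$$
By (\ref{eq:df}), the covector $d(f\circ\pi)$ is represented by the \v{C}ech cochain $h_y(x,\theta)dx$ in the first term. It vanishes if and only if there are $\eta_0,\eta_\infty$ commuting with $\theta$ which satisfy (\ref{eq:glue}) with $t=1$. They are unique, because the zeroth hypercohomology is $\Hom(\ol F,\ol F\otimes K_S)=0$. All the hypercohomology sheaves are locally free and commute with base change, so this holds for families. Thus $\Crit(f\circ\pi)$ parameterizes the sheaves $F$ on $Y_1$ whose push-forward $\ol F$ to $S$ is stable.

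Such an $F$ is stable. Conversely, suppose that $F$ is stable and $\ol F$ is not. Let $F'\subset\ol F$ be the maximal destabilizing subsheaf. Then $\chi(F')>0$. The maps $\eta_i$ glue to a map $F'\to(\ol F/F')\otimes K_S$, which is zero for slope reasons. So $F'$ is a subsheaf of $F$ on $Y_1$, a contradiction. Finally, by Proposition~\ref{prop:model}, the only effective compact cycle on $Y_1$ over $\ol\gamma$ is $\gamma$.
\end{proof}

\subsection{Stable pairs as a critical locus}
Fix $n$ and $\gamma\neq0$. Let $P_n(X,\gamma)\subset P_n(X,\beta)$ be the locus of pairs with fundamental cycle $\gamma$. Take a small ball $B_d'\subset B_d$ around $\ol\gamma$. Let $Z$ be the functor which parameterizes a number $t\in\CC$ and a stable pair on $Y_t$, with $\chi=n$ and spectral curve in $B_d'$.

\begin{lem}\label{lem:proper}
The functor $Z$ is represented by a complex space, proper over $B_d'\times\CC$. The germ of $Z_1$ along its fiber over $\ol\gamma$ is the germ of $P_n(X,\beta)$ along $P_n(X,\gamma)$.
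\end{lem}
\begin{proof}
Complete $Y_t$ to a $\PP^1$-bundle by adding a section $S_\infty$. Its normal bundle is $K_S^{-1}$. So an effective compact curve misses $S_\infty$ if and only if its intersection number with $S_\infty$ is zero. Pull the $\PP^1$-bundles back to the universal curve over $B_d'$. We obtain a locally projective family over $B_d'\times\CC$.

The relative moduli space of stable pairs on this family, with a fixed Hilbert polynomial, is proper over the base. Indeed, it is locally a closed subspace of the product of the base with Le Potier's projective moduli space~\cite{LeP} for a projective space. Impose the conditions that the intersection number with $S_\infty$ is zero, and that $\det(y-\theta)$ is the given point of $B_d'$. They define a closed subspace. This represents $Z$, because a sheaf is annihilated by $\det(y-\theta)$ by the Cayley-Hamilton theorem. The last statement follows from Proposition~\ref{prop:model}.
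\end{proof}

Scaling the fibers gives isomorphisms $Y_t\cong Y_{\lambda t}$ which do not change $V$. So after shrinking $B_d'$, the bundles $V$ which occur in $Z$ form a bounded family. They lie in an open substack $\mathfrak{B}$ of the stack of bundles on $\PP^1$ with rank $d$ and $\chi=n$, which is the quotient of a smooth variety by a general linear group. Put
$$\eE=\End(V)(1)\oplus V,\qquad
\eE^\vee\otimes\omega=(\End(V)\otimes\omega(-1))\oplus(V^\vee\otimes\omega).$$
The pairing between them is $\langle(\eta,j),(\theta,s)\rangle=\tr(\eta\theta)+j(s)$. Choose $D=\ell\cdot\infty$ with $H^1(\eE(D))=0$ for all $V\in\mathfrak{B}$.

Let $\fA$ be the vector bundle over $\mathfrak{B}$ parameterizing
$$V,\qquad\sigma=(\theta,s)\in H^0(\eE(D)),\qquad u\in H^0(\eE^\vee\otimes\omega|_D).$$
Let $\CC^\ast$ scale $u$, and set
$$W=\Res_\infty\langle u,\sigma\rangle,\qquad
\pi=\det(y-\theta)\in E=\bigoplus_{k=1}^dH^0(\oO_{\PP^1}(k)(kD)).$$
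We take $\ol\gamma\in B_d\subset E$ as the origin. The formula (\ref{eq:f}) defines $f$ on a ball $B\subset E$, and we may assume that $B_d'=B\cap B_d$. Since $\dim\mathfrak{B}=-d^2$ and $\chi(\eE)=2d^2+n$, we have
\begin{align}\label{eq:parity}
\dim\fA\equiv d+n\pmod 2.
\end{align}

\begin{prop}\label{prop:pair}
The space $Z$ is a $\CC^\ast$-invariant open substack of the family of critical loci of $W_t=W+tf\circ\pi$.
\end{prop}
\begin{proof}
We vary $u$, $\sigma$ and $V$ in turn. The computation is valid over an arbitrary base.

The derivative in $u$ vanishes if and only if $\sigma$ has no pole along $D$.

Put $\kappa=(t\,h_y(x,\theta)dx,0)$. By (\ref{eq:df}), the derivative in $\sigma$ is the functional
$$\dot\sigma\longmapsto\Res_\infty\langle u,\dot\sigma\rangle+\oint\langle\kappa,\dot\sigma\rangle
=\oint\langle\kappa-\widetilde u,\dot\sigma\rangle,$$
where $\widetilde u$ is any extension of $u$ to $\Delta_\infty$. Under Serre duality, it is the \v{C}ech class of $\kappa-\widetilde u$ in $H^1(\eE^\vee\otimes\omega(-D))$. So it vanishes if and only if there are sections $\tau_i$ of $\eE^\vee\otimes\omega$ over $\Delta_i$ with
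$$\tau_\infty|_D=u,\qquad\tau_\infty-\tau_0=\kappa.$$
They are unique, since $H^0(\eE^\vee\otimes\omega(-D))=0$. We can write $\tau_i=(\eta_i,j)$, where $j$ is a global section of $V^\vee\otimes\omega$ and the $\eta_i$ satisfy (\ref{eq:glue}).

Assume that these two conditions hold. A first order deformation of $V$ is given by regluing with a section $a$ of $\End(V)$ over the circle. As $H^1(\eE(D))=0$, it extends to a deformation $(\dot\sigma_0,\dot\sigma_\infty)$ of $\sigma$, with $\dot\sigma_0-\dot\sigma_\infty=([a,\theta],as)$. The derivative of $W_t$ in this direction is
$$\oint\langle\kappa-\tau_\infty,\dot\sigma_\infty\rangle
=\oint\langle\tau_0,\dot\sigma_0-\dot\sigma_\infty\rangle
=\oint\tr\bigl(a([\theta,\eta_0]+s\otimes j)\bigr).$$
Here we used that $\langle\tau_0,\dot\sigma_0\rangle$ is holomorphic on $\Delta_0$. Hence the critical locus parameterizes the data $(V,\theta,s,\eta_0,\eta_\infty,j)$, without poles, which satisfy (\ref{eq:glue}) and the ADHM equation
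$$[\theta,\eta_i]+s\otimes j=0.$$

Consider the open substack where $s$ generates the fiber of $V$ under $\theta$ and $\eta_i$ at some point of $\PP^1$. The scheme of matrix solutions of the ADHM equation with $s$ cyclic is smooth, and $j$ vanishes on it~\cite[Chapter~2]{Nak}. So in any family in this substack, $j$ vanishes on an open set which meets every fiber $\PP^1$. Therefore $j=0$. The remaining data are exactly a stable pair on $Y_t$. The $\CC^\ast$-action scales $t$ and the $\eta_i$, so it preserves this substack.
\end{proof}

\subsection{Comparison with the local plane}
We recall the sheaves used in~\cite{Zh}. The moduli space $P_n(\Tot(K_{\PP^2}),d)$ is open in the $(-1)$-shifted cotangent stack of the derived stack of pairs $\oO_{\PP^2}\to\ol F$, by~\cite{T3}. A stable pair corresponds to its push-forward, with the covector given by the Higgs field $\ol F\to\ol F\otimes K_{\PP^2}$. A shifted cotangent stack has a canonical orientation, and hence a perverse sheaf of vanishing cycles. Let
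$$\pP_{n,d}\in D^b_c(|\oO_{\PP^2}(d)|)$$
be the direct image of its restriction to $P_n(\Tot(K_{\PP^2}),d)$.

Suppose that a derived stack is the zero locus of a section of a vector bundle on a smooth stack. Then its shifted cotangent stack is the critical locus of the fiberwise linear function $W$ on the dual bundle. The above perverse sheaf is then $\phi_W\QQ$, shifted by the dimension of the dual bundle~\cite{Kin}.

\begin{prop}\label{prop:key}
We have
$$\int_{P_n(X,\gamma)}\nu\,de=[-1]^{n+d}\,\Phi_f(\pP_{n,d},\ol\gamma),$$
where $\nu$ is the function of the scheme $P_n(X,\beta)$.
\end{prop}
\begin{proof}
Over $\mathfrak{B}$, the derived stack of pairs on $S$ is the total space of $\dR\Gamma(\PP^1,\eE)$. This is the derived zero locus of the polar part map $H^0(\eE(D))\to H^0(\eE(D)|_D)$. The associated dual bundle and function are $\fA$ and $W$. By Proposition~\ref{prop:pair}, the open set of stable pairs over $B'_d$ is $Z_0$. Hence $\pP_{n,d}\cong\kK_0[\dim\fA]$ near $\ol\gamma$.

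By Lemma~\ref{lem:proper} and Proposition~\ref{prop:pair}, we can apply Proposition~\ref{prop:compare}. It gives
$$\int_{P_n(X,\gamma)}\nu\,de=\varepsilon^{\dim\fA}\Phi_f(\kK_0,\ol\gamma)
=(-\varepsilon)^{\dim\fA}\Phi_f(\pP_{n,d},\ol\gamma).$$
Now use (\ref{eq:parity}).
\end{proof}

\section{Generating functions of Euler characteristics}
In this section we define the exponents $n_{g,\beta,\zeta}$ and prove the results of the introduction. Statements about cycles $\gamma$ are in the setting of Section~\ref{sec:planar}. In statements about classes $\beta$, the 3-fold $X$ is projective with $K_X\cong\oO_X$.

\subsection{Gopakumar-Vafa invariants with monodromy}\label{sub:inv}
Put $g_d=(d-1)(d-2)/2$. Let $\mathcal{V}_d$ be the local system formed by the first cohomology groups of the smooth plane curves of degree $d$. For $|j|\le g_d$, let $\iI_d^j$ be the perverse intersection complex of $\bigwedge^{g_d+j}\mathcal{V}_d$ on $|\oO_{\PP^2}(d)|$. The intersection form gives $\iI^j_d\cong\iI^{-j}_d$.

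\begin{thm}\label{thm:MS}{\bf\cite[Theorem~0.4]{MS}}
We have $\dR\pi_\ast\QQ_{M_d^{\rm pl}}[d^2+1]\cong\bigoplus_j\iI^j_d[-j]$.
\end{thm}

By Proposition~\ref{prop:sheaf}, the complex $\phi_M=\phi_{f\circ\pi}\QQ[d^2+1]$ is a perverse sheaf with monodromy on a neighborhood of $M_\gamma$ in $M_\beta$. By (V1) and Theorem~\ref{thm:MS},
\begin{align}\label{eq:perv}
{}^p\mathcal{H}^j(\dR\pi_\ast\phi_M)\cong\phi_f\iI^j_d.
\end{align}

\begin{defi}\label{def:n}
We define $\bn_{g,\gamma}=\sum_\zeta n_{g,\gamma,\zeta}[\zeta]\in\Lambda$ from the stalks of (\ref{eq:perv}) by
\begin{align}\label{eq:defn}
\sum_{g\ge0}\bn_{g,\gamma}(2-q-q^{-1})^g=[-1]^d\sum_j(-q)^j\,\Phi_f(\iI^j_d,\ol\gamma).
\end{align}
We define $\bn_{g,\beta}=\sum_\zeta n_{g,\beta,\zeta}[\zeta]$ to be the integral $\int\bn_{g,\gamma}\,de$ over the Chow variety of cycles of class $\beta$.
\end{defi}

The complexes (\ref{eq:perv}) are shifted summands of $\dR\pi_\ast\phi_M$, so only roots of unity occur. We show in subsection~\ref{sub:proof} that $\bn_{g,\gamma}$ is independent of the planar model and constructible in $\gamma$. Setting $q=1$ in (\ref{eq:defn}) and using (V1), we get
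\begin{align}\label{eq:n0}
\bn_{0,\gamma}=[-1]^d(-1)^{d+1}\int_{M_\gamma}\Phi_{f\circ\pi}\,de=[-1]\int_{M_\gamma}\nu\,de.
\end{align}
This gives (\ref{eq:genus0}).

\begin{rmk}
If the monodromy is forgotten, (\ref{eq:defn}) is the formula of~\cite{MT} for the chart in Proposition~\ref{prop:sheaf}. We neither use nor prove that this chart induces the d-critical structure coming from derived geometry.
\end{rmk}

\subsection{The product formula}
We set $\bP_{n,\gamma}=\int_{P_n(X,\gamma)}\nu\,de$. By (V3), $\tr_1\bP_{n,\gamma}=e(P_n(X,\gamma))$. Below we expand $(2-q-q^{-1})^{-1}$ as $-\sum_{j\ge1}jq^j$.

\begin{thm}\label{thm:local}
With $\gamma$ running over the effective cycles supported on $C$, we have
\begin{align}\label{eq:master}
\sum_{n,\gamma}\bP_{n,\gamma}(\varepsilon q)^nv^\gamma
=\Exp\Bigl(\sum_{\gamma\ne0,\,g\ge0}\bn_{g,\gamma}(2-q-q^{-1})^{g-1}v^\gamma\Bigr).
\end{align}
In particular,
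\begin{align}\label{eq:eulocal}
\log\sum_{n,\gamma}e(P_n(X,\gamma))q^nv^\gamma
=\sum_{\gamma\neq0,\,g,\,\zeta}\ \sum_{k\ge1}n_{g,\gamma,\zeta}\frac{\zeta^k}k(2-q^k-q^{-k})^{g-1}v^{k\gamma}.
\end{align}
\end{thm}

\begin{thm}\label{thm:main}
Let $X$ be a smooth projective 3-fold with $K_X\cong\oO_X$. For each $\beta$, only finitely many $n_{g,\beta,\zeta}$ are non-zero. The formulas (\ref{eq:N}) and (\ref{eq:L}) hold. With $n_{g,\beta}=\sum_\zeta n_{g,\beta,\zeta}$, we also have
\begin{align}\label{eq:virtual}
\log Z_{\rm PT}(-q,v)=\sum_{\beta>0,\,g}\ \sum_{k\ge1}\frac{n_{g,\beta}}k(2-q^k-q^{-k})^{g-1}v^{k\beta}.
\end{align}
\end{thm}

Before the proofs, we give an example.

\begin{exam}\label{ex:width}
Let $C\cong\PP^1$ be an isolated curve with normal bundle $\oO\oplus\oO(-2)$ and width $w$. The only stable sheaf on $C$ or its thickenings with $\chi=1$ is $\oO_C$, and its moduli space is $\Spec\CC[z]/(z^w)=\Crit(z^{w+1})$; see~\cite{Kat}. By (\ref{eq:n0}), $\bn_{0,[C]}$ is the sum of the $[\zeta]$ with $\zeta^{w+1}=1$ and $\zeta\neq1$. All the other invariants vanish. Hence
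$$\sum_{n,m}e(P_n(X,m[C]))q^nv^m=\prod_{j\ge1}\bigl(1+q^jv+\cdots+(q^jv)^w\bigr)^j.$$
For $w=2$ this gives $N^{eu}_{1,[C]}=1$, $N^{eu}_{1,3[C]}=0$ and $N^{eu}_{3,3[C]}=-2/9$. Any signed version of (\ref{eq:mcf}) would give $\pm1/9$ for the last number.
\end{exam}

\subsection{Proof of Theorem~\ref{thm:local}}
Addition of plane curves is a finite morphism, and defines a convolution product of complexes on $\coprod_d|\oO_{\PP^2}(d)|$. For a complex $K$, let $K^{ss}$ be the direct sum of the semisimplifications of its perverse cohomology sheaves, each placed in its own degree.

\begin{thm}\label{thm:zhao}{\bf\cite[Theorem~1.4]{Zh}}
There is an isomorphism of $q$-graded complexes
$$\QQ\oplus\bigoplus_{d\ge1,\,n}\pP_{n,d}^{ss}[-n]\,q^n\cong
{\rm Sym}\Bigl(\bigoplus_{d\ge1,\,j}\ \bigoplus_{a,b\ge0}\iI^j_d[-1-j-2b]\,q^{j+a+b+1}\Bigr).$$
Here the symmetric algebra is taken with respect to convolution, with Koszul signs, and $q$ is even.
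\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Apply $\phi_f$ to Theorem~\ref{thm:zhao}, and take the stalks at the points $\ol\gamma$. The fiber of the $l$-fold addition map over $\ol\gamma$ is the set of decompositions $\gamma=\gamma_1+\cdots+\gamma_l$. Near each of them, $f$ pulls back to $f\boxplus\cdots\boxplus f$. By (V1) and (V2), the operation
$$K\longmapsto\bigoplus_\gamma(\phi_fK)_{\ol\gamma}\,v^\gamma$$
takes convolution powers to tensor powers, compatibly with the symmetric groups and with monodromy. So it preserves symmetric algebras. Semisimplification does not change classes in $\Lambda$, and we obtain
$$1+\sum_{n,\,\gamma\neq0}(-q)^n\Phi_f(\pP_{n,d},\ol\gamma)v^\gamma
=\Exp\Bigl(\frac{-q}{(1-q)^2}\sum_{\gamma\ne0,\,j}(-q)^j\Phi_f(\iI^j_d,\ol\gamma)v^\gamma\Bigr).$$
The substitution $v^\gamma\mapsto[-1]^{d(\gamma)}v^\gamma$ commutes with $\Exp$. By Proposition~\ref{prop:key} and (\ref{eq:defn}), it turns this identity into (\ref{eq:master}). Applying $\tr_1$ gives (\ref{eq:eulocal}).
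\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sub:proof}
\begin{proof}
Put $\bP_\gamma=\sum_n\bP_{n,\gamma}(\varepsilon q)^n$. Inverting $\Exp$ in (\ref{eq:master}), we have
\begin{align}\label{eq:log}
\sum_g\bn_{g,\gamma}(2-q-q^{-1})^{g-1}
=\sum_{k,l\ge1}\frac{\mu(k)(-1)^{l-1}}{kl}
\sum_{\substack{\gamma=k(\gamma_1+\cdots+\gamma_l)\\ \gamma_i\ne0}}
\Psi_k(\bP_{\gamma_1}\cdots\bP_{\gamma_l}).
\end{align}
By Lemma~\ref{lem:intrinsic}, the right hand side does not involve the planar model. So neither does $\bn_{g,\gamma}$.

Let $\gamma$ vary in the class $\beta$. There are finitely many decompositions of $\beta$ into effective classes, and $P_n(X,\beta')$ is empty for $n\ll0$. Hence the coefficient of $q^n$ on the right of (\ref{eq:log}) is constructible in $\gamma$, and vanishes for $n\ll0$ uniformly in $\gamma$. The series $(2-q-q^{-1})^{g-1}$ begins with $\pm q^{1-g}$. It follows that the $\bn_{g,\gamma}$ are constructible, and vanish for large $g$ uniformly in $\gamma$. This proves the finiteness.

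Integrate (\ref{eq:log}) over the Chow variety. The integral is multiplicative on products and commutes with $\Psi_k$, so we obtain (\ref{eq:log}) with classes in place of cycles. Therefore (\ref{eq:master}) also holds for classes. By~\cite{Beh}, its image under $\tr_0$ is (\ref{eq:virtual}). Its image under $\tr_1$ says that $Z^{eu}$ is the product of the right hand sides of (\ref{eq:N}) and (\ref{eq:L}). Here we use, for $g\geq1$,
$$(2-q-q^{-1})^{g-1}=\sum_{|j|<g}(-1)^j\binom{2g-2}{g-1+j}q^j.$$

It remains to match the factors with those of (\ref{eq:toda}). The logarithm of the right hand side of (\ref{eq:N}) is $\sum_{n>0,\beta>0}nN'_{n,\beta}q^nv^\beta$, where
\begin{align}\label{eq:Nprime}
N'_{n,\beta}=-\sum_{k|(n,\beta)}\frac1{k^2}\sum_\zeta n_{0,\beta/k,\zeta}\,\zeta^k.
\end{align}
The logarithm of either side of (\ref{eq:L}) has Laurent polynomials in $q$ as coefficients. So for fixed $\beta$ and $n\gg0$, both $nN'_{n,\beta}$ and $nN^{eu}_{n,\beta}$ equal the coefficient of $q^nv^\beta$ in $\log Z^{eu}$. Both $N'_{n,\beta}$ and $N^{eu}_{n,\beta}$ are periodic in $n\in\ZZ$, hence they agree for all $n$. This proves (\ref{eq:N}), and (\ref{eq:L}) follows.
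\end{proof}

\subsection{Multiple covers and Gromov-Witten invariants}
\begin{cor}\label{cor:mcf}
The formula (\ref{eq:mcfeu}) holds. Conversely, for every $k\ge1$ and $\beta>0$,
\begin{align}\label{eq:mobius}
\int_{M_\beta}\nu_k\,de=(-1)^{k-1}k^2\sum_{l|k}\mu(k/l)N^{eu}_{l,k\beta}.
\end{align}
The invariants $N^{eu}_{n,\beta}$ satisfy (\ref{eq:mcf}) for all $(n,\beta)$ if and only if $n_{0,\beta,\zeta}=0$ for all $\beta$ and all $\zeta\ne1$.
\end{cor}
\begin{proof}
The first statement follows from (\ref{eq:Nprime}) and (\ref{eq:genus0}). For $l|k$ it gives
$$N^{eu}_{l,k\beta}=\sum_{m|l}\frac{(-1)^{m-1}}{m^2}\int_{M_{k\beta/m}}\nu_m\,de,$$
and (\ref{eq:mobius}) is the M\"obius inversion of this. By the same inversion, (\ref{eq:mcf}) holds for all $(n,\beta)$ if and only if $\sum_\zeta n_{0,\beta,\zeta}\zeta^k$ is independent of $k\geq1$ for all $\beta$. The functions $k\mapsto\zeta^k$ are linearly independent, so the last statement follows.
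\end{proof}

Let $I_n(X,\beta)$ be the Hilbert scheme of subschemes of dimension at most one, with class $\beta$ and holomorphic Euler characteristic $n$.

\begin{cor}\label{cor:gw}
The formula (\ref{eq:recover}) holds for all sufficiently divisible $k$. The collection of numbers $e(I_n(X,\beta))$ determines all the $n_{0,\beta,\zeta}$, and all the genus zero Gromov-Witten invariants ${\rm GW}_{0,\beta}$ with $\beta>0$.
\end{cor}
\begin{proof}
The constructible function $\nu$ on $M_\beta$ involves finitely many roots of unity. If $k$ is even and divisible by their orders, then $\nu_k=\nu_0$. So (\ref{eq:recover}) follows from (\ref{eq:mobius}) and~\cite{Beh}.

The Euler characteristic version of the DT/PT correspondence~\cite{T4,ST} states that
$$Z^{eu}=\sum_{n,\beta}e(I_n(X,\beta))q^nv^\beta\Big/\sum_ne(I_n(X,0))q^n.$$
We saw in subsection~\ref{sub:proof} that $Z^{eu}$ determines the $N^{eu}_{n,\beta}$. By (\ref{eq:mobius}) and (\ref{eq:genus0}), these determine the $n_{0,\beta,\zeta}$. By~\cite{Par}, the series (\ref{eq:virtual}) becomes $\sum{\rm GW}_{g,\beta}\lambda^{2g-2}v^\beta$ under $q=e^{\sqrt{-1}\lambda}$. Its coefficient of $\lambda^{-2}$ gives ${\rm GW}_{0,\beta}=\sum_{k|\beta}k^{-3}n_{0,\beta/k}$.
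\end{proof}

\subsection{Problem of recovering the higher genus invariants}
The same inversion applies to (\ref{eq:eulocal}). It shows that the numbers $e(P_n(X,\gamma))$, for cycles supported on $C$, determine the local invariants $\bn_{0,\gamma}$. This fails in genus one, even after forgetting the monodromy.

\begin{exam}\label{ex:elliptic}
Let $C$ be an elliptic curve, $A$ the non-split extension of $\oO_C$ by itself, and $L$ a line bundle of order two. Then $X=\Tot(A)$ and $X'=\Tot(A\otimes L)$ have trivial canonical bundles. The pairs fixed by scaling the fibers are the graded ones, $F=\bigoplus_kF_k$ with the section in degree zero. Replacing $F_k$ by $F_k\otimes L^{-k}$ identifies the fixed loci for $X$ and $X'$. Hence
$$e(P_n(X,m[C]))=e(P_n(X',m[C]))\quad\text{for all }n,m.$$
In the class $[C]$ there are no pairs with $n<0$, and the moduli space for $n=0$ is the space of sections. This is $H^0(A)\cong\CC$ for $X$, and the reduced point $H^0(A\otimes L)=0$ for $X'$. By (\ref{eq:master}), we have $\bn_{1,[C]}=\varepsilon$ on $X$ and $\bn_{1,[C]}=1$ on $X'$. So the local genus one invariants $\tr_0\bn_{1,[C]}$ are $-1$ and $1$.
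\end{exam}

These 3-folds are not compact, and we leave the following question open.

\begin{problem}
Are there two projective Calabi-Yau 3-folds, with identified lattices of curve classes, which have the same series $Z^{eu}$ and different series $Z_{\rm PT}$?
\end{problem}

By Corollary~\ref{cor:gw}, they would have the same genus zero Gromov-Witten invariants.

\begin{thebibliography}{99}
\bibitem{AC} N.~A'Campo, Le nombre de Lefschetz d'une monodromie, \textit{Indag. Math.} 35 (1973), 113--118.
\bibitem{Beh} K.~Behrend, Donaldson-Thomas type invariants via microlocal geometry, \textit{Ann. of Math.} 170 (2009), 1307--1338.
\bibitem{Bri} T.~Bridgeland, Hall algebras and curve-counting invariants, \textit{J. Amer. Math. Soc.} 24 (2011), 969--998.
\bibitem{DP} B.~Davison and T.~P\u{a}durariu, Deformed dimensional reduction, \textit{Geom. Topol.} 26 (2022), 721--776.
\bibitem{Dia} D.-E.~Diaconescu, Moduli of ADHM sheaves and the local Donaldson-Thomas theory, \textit{J. Geom. Phys.} 62 (2012), 763--799.
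\bibitem{Dim} A.~Dimca, \textit{Sheaves in topology}, Springer, 2004.
\bibitem{DIW} A.~Doan, E.~Ionel and T.~Walpuski, The Gopakumar-Vafa finiteness conjecture, arXiv:2103.08221.
\bibitem{Fer} F.~Ferrari, Planar diagrams and Calabi-Yau spaces, \textit{Adv. Theor. Math. Phys.} 7 (2003), 619--665.
\bibitem{IP} E.~Ionel and T.~Parker, The Gopakumar-Vafa formula for symplectic manifolds, \textit{Ann. of Math.} 187 (2018), 1--64.
\bibitem{JST} C.~Joi\c{t}a, M.~Stockinger and M.~Tib\u{a}r, Tame deformations of highly singular function germs, arXiv:2310.07340.
\bibitem{Kat} S.~Katz, Genus zero Gopakumar-Vafa invariants of contractible curves, \textit{J. Differential Geom.} 79 (2008), 185--195.
\bibitem{Kin} T.~Kinjo, Dimensional reduction in cohomological Donaldson-Thomas theory, \textit{Compos. Math.} 158 (2022), 123--167.
\bibitem{KK} T.~Kinjo and N.~Koseki, Cohomological $\chi$-independence for Higgs bundles and Gopakumar-Vafa invariants, arXiv:2112.10053.
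\bibitem{KM} T.~Kinjo and N.~Masuda, Global critical chart for local Calabi-Yau threefolds, arXiv:2112.10052.
\bibitem{Le} L\^e D\~ung Tr\'ang, Some remarks on relative monodromy, in \textit{Real and complex singularities (Oslo, 1976)}, Sijthoff and Noordhoff, 1977, 397--403.
\bibitem{LeP} J.~Le~Potier, \textit{Syst\`emes coh\'erents et structures de niveau}, Ast\'erisque 214, 1993.
\bibitem{Mas} D.~Massey, The Sebastiani-Thom isomorphism in the derived category, \textit{Compos. Math.} 125 (2001), 353--362.
\bibitem{MS} D.~Maulik and J.~Shen, Cohomological $\chi$-independence for moduli of one-dimensional sheaves and moduli of Higgs bundles, \textit{Geom. Topol.} 27 (2023), 1539--1586.
\bibitem{MTh} D.~Maulik and R.~P.~Thomas, Sheaf counting on local K3 surfaces, \textit{Pure Appl. Math. Q.} 14 (2018), 419--441.
\bibitem{MT} D.~Maulik and Y.~Toda, Gopakumar-Vafa invariants via vanishing cycles, \textit{Invent. Math.} 213 (2018), 1017--1097.
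\bibitem{Nak} H.~Nakajima, \textit{Lectures on Hilbert schemes of points on surfaces}, Amer. Math. Soc., 1999.
\bibitem{PT} R.~Pandharipande and R.~P.~Thomas, Curve counting via stable pairs in the derived category, \textit{Invent. Math.} 178 (2009), 407--447.
\bibitem{Par} J.~Pardon, Universally counting curves in Calabi-Yau threefolds, arXiv:2308.02948.
\bibitem{ST} J.~Stoppa and R.~P.~Thomas, Hilbert schemes and stable pairs: GIT and derived category wall crossings, \textit{Bull. Soc. Math. France} 139 (2011), 297--339.
\bibitem{T1} Y.~Toda, Generating functions of stable pair invariants via wall-crossings in derived categories, arXiv:0806.0062.
\bibitem{T4} Y.~Toda, Curve counting theories via stable objects I. DT/PT correspondence, \textit{J. Amer. Math. Soc.} 23 (2010), 1119--1157.
\bibitem{T2} Y.~Toda, Stability conditions and curve counting invariants on Calabi-Yau 3-folds, \textit{Kyoto J. Math.} 52 (2012), 1--50.
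\bibitem{T3} Y.~Toda, \textit{Categorical Donaldson-Thomas theory for local surfaces}, Lecture Notes in Math. 2350, Springer, 2024.
\bibitem{Zh} L.~Zhao, Gopakumar-Vafa invariants and Macdonald formula II, arXiv:2609.17244. Also issued as \textit{The GV/PT correspondence for local del Pezzo surfaces}; our numbering follows the version with the first title.
\end{thebibliography}

\end{document}
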